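\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\fD}{\mathfrak D}
\newcommand{\sH}{\mathscr H}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\bc}{\mathbf c}
\numberwithin{equation}{section}
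\allowdisplaybreaks

\begin{document}

\title[Centered moments of large even and odd orthogonal families]{The $n^{th}$ centered moments of large even and odd orthogonal families of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M50, 11F11, 11F72, 11L05}
\keywords{Centered moments, low-lying zeros, root numbers, hyper-Kloosterman sums.}

\begin{abstract}
Assuming GRH, we compute the $n$th centered moments of the one-level densities of holomorphic newforms of level $q\asymp Q$, separately for each sign of the functional equation. They agree with the Katz--Sarnak predictions whenever the supports of the Fourier transforms add up to less than $11/3$. The previous ranges were $2$ for general $n$ and $3$ for $n=1$. For the two signs together we recover the range $4$ of Chandee, Lee and Li. Both results hold for every even weight, with or without harmonic weights, and with lower order terms down to a power saving. The root number is handled by applying the delta method to one entry of a matrix in $SL_3(\Z)$.
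\end{abstract}

\maketitle

\section{Introduction}

Katz and Sarnak \cite{KaSa} attach a classical compact group to a family of $L$-functions. They predict that the zeros near the central point are distributed like the eigenvalues near $1$ of a large random element of that group. For holomorphic newforms the group is the orthogonal group, and the prediction has two halves: forms with root number $\pm1$ correspond to matrices of determinant $\pm1$.

The known cases restrict the support of the Fourier transform of the test function. Under the Generalized Riemann Hypothesis (GRH), Iwaniec, Luo and Sarnak \cite{ILS} found the one-level density of each half for support in $(-2,2)$. Baluyot, Chandee and Li \cite{BCL} averaged over the level and reached $(-4,4)$. After work of Cheek et al.\ \cite{Cheek}, Chandee, Lee and Li \cite{CLL} obtained all centered moments with total support less than $4$. These three papers treat only the union of the two halves. The purpose of this paper is to separate them.

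Fix an even $k\ge2$, and let $\mathcal H_k(q)$ be the set of normalized newforms of weight $k$, level $q$ and trivial nebentypus. For $f\in\mathcal H_k(q)$ we have
$$\Lambda_f(z):=\Big(\frac{\sqrt q}{2\pi}\Big)^{z}\Gamma\big(\tfrac k2+z\big)L\big(\tfrac12+z,f\big)=\epsilon_f\Lambda_f(-z),\qquad \epsilon_f=\pm1 .$$
By GRH we mean the Riemann Hypothesis for the standard $L$-functions of unitary cuspidal representations of $GL(d)$ over $\mathbb Q$ with $d\le3$. Write the zeros of $\Lambda_f$ as $i\gamma_{j,f}$, and put $\mathcal U=\frac{\log Q}{2\pi}$. We count $f$ with weight
$$\varpi_f=\omega_f:=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\|f\|^2}\quad\text{(harmonic case)},\qquad\text{or}\qquad \varpi_f=\frac{12}{(k-1)q}\quad\text{(natural case)}.$$
Let $\Psi$ be smooth and compactly supported in $(0,\infty)$, with $\int\Psi\neq0$. For even Schwartz functions $\Phi_1,\dots,\Phi_n$, define
$$\mathscr L_n^{\pm}(Q):=\frac1{N^\pm(Q)}\sum_q\Psi\Big(\frac qQ\Big)\sum_{\substack{f\in\mathcal H_k(q)\\ \epsilon_f=\pm1}}\varpi_f\prod_{i=1}^n\bigg[\sum_j\Phi_i(\mathcal U\gamma_{j,f})-\widehat\Phi_i(0)-\frac{\Phi_i(0)}2\bigg],$$
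where $N^\pm(Q)$ is the same sum without the product. Define $\mathscr L_n(Q)$ in the same way with no condition on $\epsilon_f$. In the natural case, replacing $\Psi(x)$ by $x\Psi(x)$ gives the unweighted average.

Now replace $\mathcal U\gamma_{j,f}$ in the product by $N\theta_j/\pi$, where $\theta_j\in(-\pi,\pi]$ runs over the eigenangles of an orthogonal matrix. Following \cite{CLL}, let $C_{even}(n)$ and $C_{odd}(n)$ be the limits as $N\to\infty$ of the Haar averages of this product over $SO(2N)$ and over $O^-(2N+2)$. Let $C(n)$ be their mean.

\begin{thm}\label{thm:main}
Assume GRH, and let $\widehat\Phi_i$ be supported in $(-\sigma_i,\sigma_i)$. In both the harmonic and the natural case the following hold.
\begin{enumerate}
\item[(i)] If $\sum_{i=1}^n\sigma_i<11/3$, then
$$\mathscr L_n^+(Q)=C_{even}(n)+O\Big(\frac1{\log Q}\Big),\qquad \mathscr L_n^-(Q)=C_{odd}(n)+O\Big(\frac1{\log Q}\Big).$$
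\item[(ii)] If $\sum_{i=1}^n\sigma_i<4$, then $\mathscr L_n(Q)=C(n)+O(1/\log Q)$.
\end{enumerate}
The same is true when $q$ is restricted to squarefree integers.
\end{thm}

Part (i) is the main point. When all the $\Phi_i$ are equal, it allows support in $(-\frac{11}{3n},\frac{11}{3n})$. Moments split by sign were first computed by Hughes and Miller \cite{HM}, and Cohen et al.\ \cite{Coh} reached $(-\frac2n,\frac2n)$. Both papers work at a single level. With an average over squarefree levels, Chandee, Li and Milinovich \cite{CLM} treated $n=1$ for support in $(-3,3)$. They describe $3$ as a natural barrier for their method, and suggest that the Kuznetsov formula on $GL(3)$ might go further. Our proof does pass through $GL(3)$.

Part (ii) contains the main theorem of \cite{CLL}, which is the limiting statement in the harmonic case with $k\ge4$. Our proof of (ii) is independent of that paper. It uses GRH only in degrees $1$ and $2$ and, in the natural case, for $L(s,\mathrm{sym}^2f)$.

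Theorem \ref{thm:main} comes from a more precise result. Let $\Phi$ be a Schwartz function on $\R^n$, even in each variable, with $\widehat\Phi$ compactly supported. Put
$$D_f(\Phi):=\sum_{j_1,\dots,j_n}\Phi(\mathcal U\gamma_{j_1,f},\dots,\mathcal U\gamma_{j_n,f}),\qquad R_f(z,w):=\prod_{j=1}^n\frac{L(\frac12+z_j,f)}{L(\frac12+w_j,f)}.$$
Since $\Lambda_f'/\Lambda_f$ is odd, the residue theorem gives $D_f(\Phi)=\mathcal I_q[R_f]$, where
\begin{equation}\label{def:Iq}
\mathcal I_q[R]:=\frac1{(\pi i)^n}\int\Phi(-i\mathcal Uw)\prod_{j=1}^n\big(\partial_{z_j}+\mathfrak g_q(w_j)\big)R(z,w)\Big|_{z=w}\,dw .
\end{equation}
Here $\mathfrak g_q(w)=\log\frac{\sqrt q}{2\pi}+\frac{\Gamma'}{\Gamma}(\frac k2+w)$, and the contours are vertical lines with $0<\tRe w_1<\dots<\tRe w_n<\frac18$. The recipe of Conrey, Farmer and Zirnbauer \cite{CFZ} models the average of $R_f$ by means of
\begin{equation}\label{def:Dq}
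\fD_q(z,w)=\mathcal A_q(z,w)\,\frac{\prod_{i<j}\zeta(1+z_i+z_j)\prod_{i\le j}\zeta(1+w_i+w_j)}{\prod_{i,j}\zeta(1+z_i+w_j)},
\end{equation}
where $\mathcal A_q$ is an Euler product defined in \S\ref{sec:euler}. For $S\subset[n]=\{1,\dots,n\}$, let $z^S$ be obtained from $z$ by changing the signs of the $z_j$ with $j\in S$, and put
$$\fD_q^S(z,w):=\fD_q(z^S,w)\prod_{j\in S}\chi_q(z_j),\qquad \chi_q(z):=\Big(\frac q{4\pi^2}\Big)^{-z}\frac{\Gamma(\frac k2-z)}{\Gamma(\frac k2+z)}.$$

\begin{thm}\label{thm:power}
Assume GRH. Let $n\ge0$, and let $\widehat\Phi$ be supported in $\sum|u_j|\le\sigma$. Suppose that $\iota=0$ and $\sigma<4$, or that $\iota=1$ and $\sigma<11/3$. Then there is $\delta=\delta(n,\sigma)>0$ such that
$$\sum_q\Psi\Big(\frac qQ\Big)\sum_{f\in\mathcal H_k(q)}\varpi_f\,\epsilon_f^{\,\iota}D_f(\Phi)=\sum_q\Psi\Big(\frac qQ\Big)\sum_{\substack{S\subset[n]\\ |S|\equiv\iota\ (2)}}\mathcal I_q[\fD_q^S]+O(Q^{1-\delta}).$$
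The same is true when $q$ is restricted to squarefree integers.
\end{thm}

\begin{rem}
A set $S$ contributes to the limit only if $\sigma>|S|$. The terms with $|S|=3$ occur in the formulas for $C_{even}(n)$ and $C_{odd}(n)$ in \cite{CLL}, but they cancel in $C(n)$. So they can be seen only by separating the signs with $n\ge3$ and total support beyond $3$. Theorem \ref{thm:main}(i) detects them; see Remark \ref{rem:three}.
\end{rem}

\begin{rem}
One would like (i) in the whole range $\sum\sigma_i<4$ of (ii). We do not prove this. The only obstruction in our argument is the term $(\cN/Q)^{3/8}$ in Proposition \ref{prop:signed}.
\end{rem}

\subsection{Outline of the paper}

Preliminary results are collected in \S\ref{sec:prelim}. In \S\ref{sec:setup} we multiply $R_f$ by
$$\cV(z):=\prod_{i<j}(z_i^2-z_j^2)$$
and cut the product into dyadic pieces. The functional equation then shortens every factor of the numerator, in the typical case to length at most $\sqrt Q$. This way of separating main terms from error terms is due to Sawin \cite{Sawin}, for moments over function fields. Here it has a second effect. Evaluated at an Eisenstein series on $GL(d)$, a piece can pick up poles from at most $d$ of its factors (Lemma \ref{lem:key}). So the continuous spectrum contributes only to the error, and the oversized terms met in \cite{CLL} do not arise. Every main term is a diagonal term.

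In \S\ref{sec:initial} we apply Petersson's formula. Without the root number we obtain sums of Kloosterman sums, which we bound in \S\ref{sec:GL2} by the switch to the complementary level used in \cite{DI,BCL}. With the root number, and a Dirichlet polynomial of length $N$, the moduli have size $C=\sqrt{N/Q}$. Poisson summation in $q$ has nonzero frequencies once $N>Q^3$, and these carry hyper-Kloosterman sums.

Bump, Friedberg and Goldfeld \cite{BFG} showed that such sums come from the matrices $\gamma\in SL_3(\Z)$ with $\gamma_{31}=0$. Buttcane \cite{Butt} gave a spectral formula for them, which we do not use. Instead, in \S\ref{sec:GL3} we detect $\gamma_{31}=0$ by the delta method of Duke, Friedlander and Iwaniec \cite{DFI}. Since $\gamma_{31}\ll C$, this needs only moduli $\ell\ll\sqrt C$. Each $\ell$ gives an inner product of two Poincar\'e series of level $\ell$, which is bounded in \S\ref{sec:poincare}. The final bound is $C^{3/4}$, and this is less than $Q$ exactly when $N<Q^{11/3}$. The comparison with random matrices is made in \S\ref{sec:rmt}.

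\section{Notation and Preliminary Results}\label{sec:prelim}

\subsection{Notation}
We assume GRH throughout. Put $Z=Q^\eta$, where $\eta>0$ is a small constant chosen at the end of \S\ref{sec:setup}. The letter $\epsilon$ denotes a positive number that is arbitrarily small compared with $\eta$. The letter $A$ denotes a constant that depends on neither $\eta$ nor $\epsilon$. Both may change at each occurrence. We write $\e(x)=e^{2\pi ix}$, $\mathfrak r_\ell(x)$ for the Ramanujan sum, and $\delta_{\mathcal C}$ for the indicator of a condition $\mathcal C$. If $M\le Q^A$, then $M^\infty$ has $O(Q^\epsilon)$ divisors up to $Q^A$.

A quantity is \emph{negligible} if it is $O(Q^{-j})$ for every $j$. A \emph{cutoff} is a smooth function of one or more variables, supported where all of them are positive and $\asymp1$, whose derivatives of order $j$ are $\ll_jQ^{(j+1)\epsilon}$. By Mellin inversion, a cutoff in several variables is, up to a negligible error, an integral of total mass $O(Q^\epsilon)$ of products of cutoffs in one variable. We refer to this as separating variables.

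\subsection{Petersson's formula and related results}
Write $g=\sum\lambda_g(m)m^{(k-1)/2}\e(mz)$ for a cusp form $g$. For coprime $r,s$, let $W_r$ be the Atkin--Lehner involution of $S_k(rs)$, and put
$$\Delta_{r,s}(m):=\sum_g\omega_g\,\lambda_g(m)\overline{\lambda_{g|W_r}(1)},$$
where $g$ runs over an orthogonal basis of $S_k(rs)$. Petersson's formula for the corresponding pair of cusps (see \cite{DI,KY}) reads
\begin{equation}\label{eq:petersson}
\Delta_{r,s}(m)=\delta_{r=m=1}+2\pi i^{-k}\sum_{\substack{c\equiv0\ (s)\\ (c,r)=1}}\frac{S(m\bar r,1;c)}{c\sqrt r}J_{k-1}\Big(\frac{4\pi\sqrt m}{c\sqrt r}\Big).
\end{equation}
By \cite[Corollary 2.2]{ILS} we also have
\begin{equation}\label{eq:weil}
\sum_g\omega_g|\lambda_g(m)|^2\ll(mrs)^\epsilon m^{1/2}.
\end{equation}

For a newform $f$, let $c_p$ be the exponent of $p$ in its level and $\xi_p$ its Atkin--Lehner eigenvalue at $p$. Thus $\epsilon_f=i^k\prod_p\xi_p$. We have $\lambda_f(p)=-\xi_p/\sqrt p$ if $c_p=1$, and $\lambda_f(p)=0$ if $c_p\ge2$. The left column in the next lemma is a form of Ng's formula \cite{Ng}.

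\begin{lem}\label{lem:sieve}
There are numbers $\cB^\iota_{a,j}$, depending on $f$ and $p$, such that
$$\Delta_{r,s}(m)=\sum_f\omega_f\prod_p\cB^{\iota_p}_{v_p(rs),\,v_p(m)},\qquad\iota_p=\delta_{p\mid r},$$
where $f$ runs over the newforms of weight $k$ and all levels. They vanish for $a<c_p$. They satisfy $\cB^0_{0,j}=\delta_{c_p=0}\lambda_f(p^j)$ and
\begin{align*}
\delta_{c_p=1}&=\cB^0_{1,0}-\sum_{j\ge0}p^{-1-j}\cB^0_{0,2j},&\xi_p\delta_{c_p=1}&=\cB^1_{1,0}+\sum_{j\ge0}p^{-\frac32-j}\cB^0_{0,2j+1},\\
\delta_{c_p=2}&=\cB^0_{2,0}-\frac p{p^2-1}\cB^0_{1,0},&\xi_p\delta_{c_p=2}&=\cB^1_{2,0}-\frac1{p^2-1}\cB^0_{1,0},\\
\delta_{c_p=a}&=\cB^0_{a,0}-\frac1p\cB^0_{a-1,0},&\xi_p\delta_{c_p=a}&=\cB^1_{a,0}\qquad(a\ge3).
\end{align*}
\end{lem}

\begin{proof}
The space $S_k(rs)$ is the orthogonal sum, over newforms $f$ of level $M\mid rs$, of the spans of $\ell^{k/2}f(\ell z)$ with $\ell\mid rs/M$. Each span is a tensor product over $p$ of spaces with basis indexed by $0\le i\le e$, where $e=a-c_p$ and $a=v_p(rs)$. The $m$th Fourier coefficient is a product of local functionals, and $W_r$ acts at $p\mid r$ as $\xi_p$ times $i\mapsto e-i$.

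By the Rankin--Selberg method (cf.\ \cite[\S5]{BM}), the Gram matrix is $\|f\|^2\bigotimes_pI_p\mathbf G_p$. Here $I_p=[\Gamma_0(p^{c_p}):\Gamma_0(p^a)]$, and $\mathbf G_p$ is the Toeplitz matrix of the probability measure on $|x|=1$ with density proportional to $|P(x)|^{-2}$, where
$$P(x)=1-\lambda_f(p)p^{-1/2}x+\delta_{c_p=0}\,p^{-1}x^2 .$$
This gives the product formula, with $\cB^0_{a,0}=(\mathbf G_p^{-1})_{00}/I_p$ and $\cB^1_{a,0}=\xi_p(\mathbf G_p^{-1})_{e0}/I_p$.

Put $\rho=\lambda_f(p)\sqrt p/(p+1)$. If $e\ge\deg P$, then the first column of $\mathbf G_p^{-1}$ is the coefficient vector of $P$ times $\sum_j\lambda_f(p^j)^2p^{-j}$. This sum equals
$$(1-\rho^2)^{-1}(1-p^{-2})^{-1},\qquad(1-p^{-2})^{-1},\qquad1$$
for $c_p=0$, $c_p=1$ and $c_p\ge2$ respectively. If $e=0$ the column is $(1)$. If $c_p=0$ and $e=1$ it is $(1,-\rho)/(1-\rho^2)$. Finally, for $c_p=0$,
$$\sum_j\frac{\lambda_f(p^{2j})}{p^{1+j}}=\frac1{(p+1)(1-\rho^2)},\qquad\sum_j\frac{\lambda_f(p^{2j+1})}{p^{3/2+j}}=\frac\rho{(p+1)(1-\rho^2)}.$$
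The six identities follow by checking each value of $c_p$.
\end{proof}

\subsection{Euler products}\label{sec:euler}
Put $\nu_f(v)=1$ in the harmonic case. In the natural case put
$$\nu_f(v)=\prod_{p^2\mid q}(1-p^{-2})\sum_{(u,q)=1}\frac{\lambda_f(u^2)}{u^{1+v}}.$$
The sum is $L(1+v,\mathrm{sym}^2f)/\zeta(2+2v)$ without its factors at $p\mid q$. In both cases $\varpi_f=\omega_f\nu_f(0)$, by the Rankin--Selberg formula for $\|f\|^2$.

By the Hecke relations, the Euler factor of $\nu_f(v)R_f(z,w)$ at $p$ has the form
\begin{equation}\label{eq:local}
\sum_{j\ge0}r_p(j)\lambda_f(p^j)\quad(p\nmid q),\qquad\mathfrak a_p+\mathfrak b_p\xi_p\quad(p\,\|\,q),\qquad\nu_p\quad(p^2\mid q).
\end{equation}
Here $\nu_p$ is $1$ or $1-p^{-2}$, and $r_p(j),\mathfrak a_p,\mathfrak b_p$ are functions of $(v,z,w)$ that do not depend on $f$. To restrict to squarefree $q$ we take $\nu_p=0$, and nothing else in the paper changes.

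For $\varsigma\ge-\frac18$, let $\mathcal T_\varsigma$ be the region where $\frac12\tRe v$, $\tRe z_j$ and $\tRe w_j$ are all at least $\varsigma$. Put $x=p^{-1/2-\varsigma}$. In $\mathcal T_\varsigma$ we have $\mathfrak a_p-1,\ \mathfrak b_p\ll p^{-1-\varsigma}$ and
\begin{equation}\label{eq:rp}
\begin{split}
r_p(j)&\ll(j+1)^Ax^j,\qquad r_p(1)=\sum_j\big(p^{-\frac12-z_j}-p^{-\frac12-w_j}\big)+O(x^3),\\
r_p(0)&=1+\sum_{i<j}p^{-1-z_i-z_j}+\sum_{i\le j}p^{-1-w_i-w_j}-\sum_{i,j}p^{-1-z_i-w_j}+O(x^4).
\end{split}
\end{equation}
Define
$$\fD_q(v,z,w):=\prod_{p\nmid q}r_p(0)\prod_{p\|q}\mathfrak a_p\Big(1-\frac1p\Big)\prod_{p^2\|q}\nu_p\Big(1-\frac p{p^2-1}\Big)\prod_{p^3\mid q}\nu_p\Big(1-\frac1p\Big).$$
By \eqref{eq:rp}, this factors as in \eqref{def:Dq}, with $\mathcal A_q(v,z,w)$ holomorphic in $\mathcal T_{-1/8}$ and
\begin{equation}\label{eq:Aq}
\mathcal A_q(v,z,w)\ll\mathcal A_q^*:=\prod_{p\mid q}(1+Ap^{-3/4}).
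\end{equation}
When $v$ is omitted it is $0$. The function $\cV(z)\fD_q$ is holomorphic in the part of $\mathcal T_{-1/8}$ where all $\tRe w_j>0$.

\subsection{Some consequences of GRH}

\begin{defi}
A \emph{kernel} with lengths $X_1,\dots,X_{2n}\in[Q^{-A},Q^A]$ is a function
$$\cG(z,w)=\cV(z)\,g(z,w)\prod_{j=1}^nX_j^{z_j}X_{n+j}^{w_j}.$$
Here $g$ is holomorphic when all real parts are positive, and $g\ll_jQ^\epsilon(1+|z|+|w|)^{-j}$ for every $j$, locally uniformly in the real parts. We put
$$\cN=X_1\cdots X_{2n},\qquad E_d=\max_{I\subset[n],\ |I|\le d}\ \prod_{j\in I}X_j^{1/2},$$
and call $\cN$ the total length. Integrating on lines of positive real part, we write
$$\cG[R]=\frac1{(2\pi i)^{2n}}\int R\,\cG\,dz\,dw,\qquad\cG_Z[R]=\frac1{2\pi i}\int\cG[R(v,\cdot,\cdot)]\,Z^v\Gamma(v)\,dv.$$
\end{defi}

Let $q_0\ll Q$ and $t\mid q_0^\infty$ with $t\le Z$, and let $b$ be holomorphic and $O(Q^\epsilon)$ in $\mathcal T_0$. Put
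\begin{equation}\label{def:a0}
a_0(m)=\delta_{(m,q_0^\infty)=t}\ t^{-1/2}\,\cG_Z\Big[b\prod_{p\nmid q_0}r_p(v_p(m))\Big].
\end{equation}
Moving all contours to the right shows that $a_0(m)\ll_jQ^\epsilon(1+m/Z^3\cN)^{-j}$.

\begin{defi}
An \emph{admissible sequence of length $N$} is $a(m)=a_0(m)W(m/N)$, where $W$ is a cutoff and $1\ll N\le Z^4\cN$.
\end{defi}

Thus $a_0$ is a sum of $O(\log Q)$ admissible sequences and a negligible tail. Admissibility is preserved by complex conjugation and by multiplication by cutoffs in $m/N$.

For $d\le3$, let $\mathfrak A_d$ be the set of isobaric sums of total degree $d$ of unitary cuspidal representations. Let $\mathfrak c(\pi)$ be the analytic conductor. We use three standard facts about a cuspidal $\pi\in\mathfrak A_d$.
\begin{enumerate}
\item[(a)] Its local roots are at most $p^{1/2}$ in modulus, and at most $p^{2/5}$ at unramified primes \cite{LRS}.
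\item[(b)] $L(1+\epsilon,\pi\times\tilde\pi)\ll\mathfrak c(\pi)^\epsilon$ \cite{Li}.
\item[(c)] $L(s,\pi)^{\pm1}\ll(\mathfrak c(\pi)(1+|s|))^\epsilon$ for $\tRe s\ge\frac12+\epsilon$, at distance at least $\epsilon$ from a pole. This is Littlewood's consequence of GRH. Its proof by the Borel--Carath\'eodory and three circles theorems needs no bound on the local roots beyond (a).
\end{enumerate}
Call $\pi\in\mathfrak A_d$ \emph{polar} if $L(s,\pi)$ has a pole $1+i\tau$ with $|\tau|\le T_0$. Here $T_0=Q^\epsilon$, with $\epsilon$ larger than in the bounds for our cutoffs.

\begin{lem}\label{lem:key}
Let $a$ be admissible, let $M\le Q^A$ be a multiple of $q_0$, and let $m_0\mid M^\infty$. If $\pi\in\mathfrak A_d$ is unramified outside $M$, then
$$\sum_{(m,M)=1}a(m_0m)\lambda_\pi(m)\ll(Q\mathfrak c(\pi))^\epsilon\,m_0^{-1/2}\big(1+E_d\,\delta_{\pi\ \mathrm{polar}}\big).$$
\end{lem}

\begin{proof}
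We remove $W$ by Mellin inversion. This twists $\pi$ by $|\cdot|^{i\tau}$, and the range $|\tau|>T_0/2$ is negligible. The factors at $p\mid M$, together with $t^{-1/2}b$, form a holomorphic function of size $O(Q^\epsilon m_0^{-1/2})$ in $\mathcal T_0$. Write $L^M$ for the $L$-function without its factors at $p\mid M$. By \eqref{eq:rp}, the other primes give
$$\prod_{p\nmid M}\sum_jr_p(j)\lambda_\pi(p^j)=\prod_{j=1}^n\frac{L^M(\frac12+z_j,\pi)}{L^M(\frac12+w_j,\pi)}\prod_{p\nmid M}\Big(1+O\big(\theta_p^2p^{-1-2\epsilon}\big)\Big)$$
in $\mathcal T_\epsilon$, where $\theta_p\le p^{2/5}$ is the largest modulus of a local root.

For a cuspidal constituent $\pi'$ of $\pi$, unitarity and $d\le3$ imply that each coefficient of the Hecke polynomial at $p$ has modulus $1$ or $|\lambda_{\pi'}(p)|$. Hence $\theta_p\ll1+\sum_{\pi'}|\lambda_{\pi'}(p)|$. By (b), the last product is holomorphic and $O(\mathfrak c(\pi)^\epsilon)$.

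Move all contours from the region of absolute convergence to the boundary of $\mathcal T_\epsilon$. Only the $z_j$ cross poles. These are the zeros of a monic polynomial $P(z)$ of degree at most $d$, and they lie on $\tRe z=\frac12$. Let $\mathcal C$ be the boundary of the union of the discs of radius $\epsilon$ about them. We obtain one term for each $I\subset[n]$, in which $z_j\in\mathcal C$ for $j\in I$ and $\tRe z_j=\epsilon$ otherwise.

This term vanishes if $|I|>\deg P$. Indeed, the integrand is $\cV(z)/\prod_{j\in I}P(z_j)$ times a holomorphic function. If $P$ has simple zeros, then two of the $z_j$ coincide in every residue, so $\cV=0$ there. The general case follows by continuity in the zeros of $P$.

By (a) and (c), each remaining term is $\ll(Q\mathfrak c(\pi))^\epsilon m_0^{-1/2}\prod_{j\in I}X_j^{1/2}$. If $\pi$ is not polar, the decay of $g$ supplies a negligible factor whenever $I\neq\emptyset$.
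\end{proof}

The next lemma detects polar representations with Hecke operators.

\begin{lem}\label{lem:amp}
Let $X$ be a large fixed power of $Q$. For $\nu=1,2,3$ there are real numbers $\alpha_\nu(p)$, supported on primes $p\asymp X^\nu$, with $\sum_p\alpha_\nu(p)^2\ll Q^\epsilon X^{-\nu}$ and such that for all $\pi\in\mathfrak A_d$,
$$\delta_{\pi\ \mathrm{polar}}\ll\sum_{\nu=1}^3\Big|\sum_p\alpha_\nu(p)\lambda_\pi(p)\Big|^2+X^{-1/6}\mathfrak c(\pi)^\epsilon.$$
\end{lem}

\begin{proof}
Choose a real even $\phi_0\in C_c^\infty(\R)$ such that $\phi_1(\tau)=\int\phi_0(x)e^{i\tau x}dx$ is nonnegative and at least $1$ on $[-1,1]$. Put $\alpha_\nu(p)=T_0\,\phi_0(T_0\log(p/X^\nu))\frac{\log p}p$. Let $1+i\tau_j$ be the poles of $L(s,\pi)$, with multiplicity. The explicit formula, with (a) for the higher prime powers, gives
$$\sum_p\alpha_\nu(p)\lambda_\pi(p)=s_\nu+O\big(X^{-1/10}(Q\mathfrak c(\pi))^\epsilon\big),\qquad s_\nu=\sum_j\phi_1(\tau_j/T_0)X^{i\nu\tau_j}.$$
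The sequence $s_\nu$ satisfies a linear recurrence of order at most $3$ whose roots have modulus $1$. As in Tur\'an's power sum method, it follows that $|s_0|\le7\max_{1\le\nu\le3}|s_\nu|$. If $\pi$ is polar, then $s_0\ge1$.
\end{proof}

\section{Setup of the Proof of Theorem \ref{thm:power}}\label{sec:setup}

Theorem \ref{thm:power} follows from two propositions, in which $\Psi$ may be any cutoff.

\begin{prop}\label{prop:unsigned}
For every kernel $\cG$,
$$\sum_q\Psi\Big(\frac qQ\Big)\bigg(\sum_{f\in\mathcal H_k(q)}\varpi_f\,\cG[R_f]-\cG[\fD_q]\bigg)\ll\frac{Q^{1+\epsilon}}{Z^{1/10}}+Z^A\Big(\frac{\cN^{1/2}}Q+E_2\Big).$$
\end{prop}

\begin{prop}\label{prop:signed}
For every kernel $\cG$ with $X_1,\dots,X_n\le Q^{1/3}$ and $\cN\le Q^4$,
$$\sum_q\Psi\Big(\frac qQ\Big)\sum_{f\in\mathcal H_k(q)}\varpi_f\,\epsilon_f\,\cG[R_f]\ll\frac{Q^{1+\epsilon}}{Z^{1/10}}+Z^A\Big(\Big(\frac\cN Q\Big)^{3/8}+Q^{2/3}\Big).$$
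\end{prop}

We now deduce the theorem. Enlarging $\sigma$ if necessary, write $\sigma=4-\delta_0$ if $\iota=0$ and $\sigma=\frac{11}3-\delta_0$ if $\iota=1$, with $0<\delta_0\le\frac12$.

\subsection{Decomposition into kernels}
Take $\tRe w_j=4j\epsilon$ in \eqref{def:Iq}. In each variable, Cauchy's formula gives
$$(\partial_z+\mathfrak g)R\big|_{z=w}=\frac1{2\pi i}\bigg(\int_{(\tRe w+\epsilon)}-\int_{(\tRe w-\epsilon)}\bigg)R\,e^{(z-w)^2}\Big(\frac1{(z-w)^2}+\frac{\mathfrak g}{z-w}\Big)dz.$$
This applies to $R_f$ and to each $\fD_q^S$. Write $\bs=(z,w)$ and $\mathfrak g_q=\mathfrak g_Q+\frac12\log(q/Q)$, and absorb powers of $\log(q/Q)$ into $\Psi$. We may then replace $\mathcal I_q[R]$ by $(2\pi i)^{-2n}\int_{(\bc)}R\,\cV\mathcal F\,d\bs$, where
$$\mathcal F(\bs)=\frac{\Phi(-i\mathcal Uw)}{\cV(z)}\prod_je^{(z_j-w_j)^2}\mathfrak h_j,\qquad\mathfrak h_j\in\Big\{\frac1{(z_j-w_j)^2},\ \frac1{z_j-w_j},\ \frac{\mathfrak g_Q(w_j)}{z_j-w_j}\Big\}.$$
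On the contour $(\bc)$ we have $\tRe z_j=(4j\pm1)\epsilon$, so $|\cV|\gg_\epsilon1$ near it. Therefore
$$\check{\mathcal F}(\bx)=\frac1{(2\pi i)^{2n}}\int_{(\bc)}\mathcal F(\bs)e^{-(\bs-\bc)\cdot\bx}\,d\bs$$
is a Schwartz function on $\R^{2n}$, and each of its seminorms is $O(Q^\epsilon)$.

We may add the same $y>0$ to all the real parts without meeting a pole. Since $\Phi(-i\mathcal Uw)=\int\widehat\Phi(u)Q^{u\cdot w}du$, letting $y\to\infty$ shows that $\check{\mathcal F}(\bx)=0$ for $\sum x_j>\sigma\log Q$. A smooth partition of unity at unit scale now gives, on $(\bc)$,
$$\cV\mathcal F=\sum_{\substack{\bx\in\Z^{2n}\\ \sum x_j\le\sigma\log Q+2n}}\frac{\cG_\bx}{(1+|\bx|)^{2n+1}},\qquad\cG_\bx(\bs)=\cV(z)\,g_\bx(\bs)\,e^{(\bs-\bc)\cdot\bx}.$$
Here $g_\bx$ is entire and $\ll_jQ^\epsilon(1+|\bs|)^{-j}$ in vertical strips, uniformly in $\bx$. It suffices to prove, uniformly for $\cG=\cG_\bx$, that
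\begin{equation}\label{eq:piece}
\sum_q\Psi\Big(\frac qQ\Big)\bigg(\sum_f\varpi_f\epsilon_f^{\,\iota}\,\cG[R_f]-\sum_{|S|\equiv\iota\ (2)}\cG[\fD_q^S]\bigg)\ll Q^{1-\delta}.
\end{equation}

If some $x_j<-\log Q$, move the corresponding variable to real part $\frac18$. Then $\cG[R_f]$ and all the $\cG[\fD_q^S]$ are $O(Q^{-1/8+\epsilon})$, and \eqref{eq:piece} follows. Otherwise $\cG$ is a kernel with lengths $X_j=e^{x_j}$ and $\cN\ll Q^\sigma$.

\subsection{Applying the functional equation}
Let $S_0=\{j\in[n]:X_j>\sqrt Q\}$. We claim that
\begin{equation}\label{eq:wrongS}
\cG[\fD_q^S]\ll Q^{-1/16+\epsilon}\qquad(S\neq S_0).
\end{equation}
If there is $j\in S_0\setminus S$, move $z_j$ to real part $-\frac18$, which gains $X_j^{-1/8}$. If there is $j\in S\setminus S_0$, move $z_j$ to real part $\frac18$, which gains $(X_j/Q)^{1/8}$. No pole is crossed, because of the factor $\cV$. This proves \eqref{eq:wrongS}.

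For $S\subset[n]$, put $\cG^S(z,w)=\cG(z^S,w)\prod_{j\in S}\chi_q(-z_j)$. The functional equation and the substitution $z\mapsto z^S$ give
$$\cG[R_f]=\epsilon_f^{|S|}\cG^S[R_f],\qquad\cG^S[\fD_q]=\cG[\fD_q^S].$$
Since $\cV(z^S)=\cV(z)$, the function $\cG^S$ is a kernel times $(q/Q)^{z_S}$, where $z_S=\sum_{j\in S}z_j$. In this kernel $X_j$ is replaced by $Q/X_j$ for $j\in S$. We remove the dependence on $q$ by writing
$$\Psi(x)x^{z_S}=\frac{\Psi_0(x)}{2\pi}\int\widetilde\Psi(z_S+i\tau)x^{-i\tau}\,d\tau,$$
where $\widetilde\Psi$ is the Mellin transform and $\Psi_0$ is a cutoff equal to $1$ on $\supp\Psi$. The range $|\tau|>Q^\epsilon$ is negligible. So both propositions apply to $\cG^S$.

Let $\cN'$ be the total length of $\cG^{S_0}$. Let $X'\le\sqrt Q$ be the largest of its first $n$ lengths, attained at the index $j_0$. Put $X_*=Q^{1/3}$ if $\iota=1$, and $X_*=Q^{\delta_0/4}$ if $\iota=0$. We always have $\cN'\le\cN$, and we have $\cN'\le\cN X'^2/Q$ if $S_0\neq\emptyset$. In particular, if $|S_0|\not\equiv\iota\pmod2$, then
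\begin{equation}\label{eq:Nprime}
\cN'\ll Q^{11/3-\delta_0}\quad(\iota=1),\qquad\cN'\ll Q^{3-\delta_0}X'^2\quad(\iota=0).
\end{equation}

\emph{Case 1: $|S_0|\equiv\iota$.} Apply Proposition \ref{prop:unsigned} to $\cG^{S_0}$. It has total length $\ll Q^{4-\delta_0}$ and $E_2\le Q^{1/2}$.

\emph{Case 2: $|S_0|\not\equiv\iota$ and $X'>X_*$.} Let $S$ be the symmetric difference of $S_0$ and $\{j_0\}$, and apply Proposition \ref{prop:unsigned} to $\cG^S$. By \eqref{eq:Nprime}, its total length is $\cN'Q/X'^2\ll Q^{4-\delta_0}$. One of its first $n$ lengths is $Q/X'$ and the others are at most $X'$, so again $E_2\le Q^{1/2}$.

\emph{Case 3: $|S_0|\not\equiv\iota$, and $X'\le X_*$ or $n=0$.} Apply Proposition \ref{prop:signed} to $\cG^{S_0}$. By \eqref{eq:Nprime}, $\cN'\ll Q^{11/3-\delta_0}$, and even $\cN'\ll Q^{3-\delta_0/2}$ if $\iota=0$.

In each case \eqref{eq:wrongS} accounts for the remaining sets $S$. The left side of \eqref{eq:piece} is therefore
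$$\ll Q^{1+\epsilon}Z^{-1/10}+Z^AQ^{1-3\delta_0/8}+Q^{15/16+\epsilon}.$$
Taking $\eta$ small in terms of $\delta_0$ and $A$ proves Theorem \ref{thm:power}.

\section{Initial steps toward the proofs of Propositions \ref{prop:unsigned} and \ref{prop:signed}}\label{sec:initial}

In this section $\iota=0$ refers to Proposition \ref{prop:unsigned} and $\iota=1$ to Proposition \ref{prop:signed}. Moving $v$ to real part $-\frac14$ gives
$$\varpi_f\cG[R_f]=\omega_f\big(\cG_Z[\nu_fR_f]+O(Q^\epsilon Z^{-1/4})\big),\qquad\cG[\fD_q]=\cG_Z[\fD_q]+O(Q^\epsilon Z^{-1/4}).$$
So we may work with $\cG_Z$.

Let $p^a\|q$ with $a\ge1$. By Lemma \ref{lem:sieve}, the product of $\delta_{c_p=a}\xi_p^{\,\iota}$ and the Euler factor in \eqref{eq:local} is a linear combination of the $\cB^{\iota'}_{a',j}$ with $a'\in\{a-1,a\}$. We write it as
$$\sum_{j\ge0}r_p(j)\cB^\iota_{a,j}+\sum_{a',\iota',j}b_p(a;a',\iota',j)\,\cB^{\iota'}_{a',j},$$
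so that the first sum has the same coefficients as at an unramified prime. By Lemma \ref{lem:sieve} and \eqref{eq:rp}, in $\mathcal T_0$ we have
\begin{equation}\label{eq:bp}
b_p(a;a',\iota',j)\ll(j+1)^Ap^{-j/2},\qquad b_p(1;a',\iota',0)\ll p^{-1}.
\end{equation}
Multiply over $p$, and let $q_0$ be the part of $q$ at which the second sum is chosen. We obtain
\begin{equation}\label{eq:expand}
\sum_{f\in\mathcal H_k(q)}\omega_f\epsilon_f^{\,\iota}\cG_Z[\nu_fR_f]=i^{k\iota}\sum_{\substack{q=q_0q_1\\ (q_0,q_1)=1}}\ \sum_{\substack{r_0s_0\mid q_0,\ t\mid q_0^\infty\\ (r_0,s_0)=1}}\ \sum_{(m,q_0)=1}\cG_Z\Big[b\prod_{p\nmid q_0}r_p(v_p(m))\Big]\Delta_{r,s}(tm).
\end{equation}
Here $(r,s)=(r_0,s_0q_1)$ if $\iota=0$, and $(r,s)=(r_0q_1,s_0)$ if $\iota=1$. The function $b$ is the product of the relevant $b_p$ over $p\mid q_0$, and it does not depend on $q_1$. Let $\|b\|$ be its supremum in $\mathcal T_0$.

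We first discard the terms with $q_0t>Z$. Compute $\Delta_{r,s}$ in a basis of eigenforms for the Hecke operators away from $rs$. Write $m=m_0m'$ with $m_0\mid q_1^\infty$ and $(m',q)=1$, and apply Lemma \ref{lem:key} to the sum over $m'$, using \eqref{def:a0} with $t=1$. Cusp forms are not polar. By Cauchy's inequality and \eqref{eq:weil}, the sum over $m$ in \eqref{eq:expand} is $\ll Q^\epsilon\|b\|t^{1/4+\epsilon}$. After summing over $q_1$, the terms with $q_0t>Z$ contribute
$$\ll Q^{1+\epsilon}Z^{-1/10}\sum_{q_0,r_0,s_0,t}\|b\|\,q_0^{-9/10}t^{7/20+\epsilon}\ll Q^{1+\epsilon}Z^{-1/10}.$$
Indeed, by \eqref{eq:bp} the sum is bounded by $\prod_p(1+O(p^{-21/20+\epsilon}))$.

For $q_0t\le Z$ we apply \eqref{eq:petersson}. If $\iota=1$ there is no diagonal term, since $q_1>1$. If $\iota=0$, the diagonal terms are those with $r_0=t=m=1$. We restore the diagonal terms with $q_0>Z$, with the same error as above. Their total is then $\cG_Z[\fD_q]$. To see this, note that at $p\mid q$ we are adding up the coefficients of the $\cB^0_{a',0}$, and by Lemma \ref{lem:sieve} this gives the factor of $\fD_q$ at $p$.

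In the remaining terms we remove the condition $(q_1,q_0)=1$ by M\"obius inversion, and rename $s_0q_1$ (if $\iota=0$) or $r_0q_1$ (if $\iota=1$) as $q$. We are left with $O(Q^\epsilon Z)$ sums $\Sigma_\iota$, where
\begin{align*}
\Sigma_0&=\sum_ma(m)\sum_{q\equiv0\ (s)}\Psi\Big(\frac q{Q'}\Big)\sum_{\substack{c\equiv0\ (q)\\ (c,r)=1}}\frac{S(m\bar r,1;c)}{c\sqrt r}J_{k-1}\Big(\frac{4\pi\sqrt m}{c\sqrt r}\Big),\\
\Sigma_1&=\sum_ma(m)\sum_{q\equiv0\ (r)}\Psi\Big(\frac q{Q'}\Big)\sum_{\substack{c\equiv0\ (s)\\ (c,q)=1}}\frac{S(m\bar q,1;c)}{c\sqrt q}J_{k-1}\Big(\frac{4\pi\sqrt m}{c\sqrt q}\Big).
\end{align*}
Now $a$ is admissible of length $N\le Z^4\cN$, the integers $r,s\le Z^2$ are coprime, and $Q/Z\le Q'\le Q$. The two propositions are reduced to the following lemmas.

\begin{lem}\label{lem:Sigma0}
We have $\Sigma_0\ll Z^A(N^{1/2}/Q+E_2)$.
\end{lem}

\begin{lem}\label{lem:Sigma1}
Under the hypotheses of Proposition \ref{prop:signed},
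$$\Sigma_1\ll Q^{1+\epsilon}Z^{-2}+Z^A\big((N/Q)^{3/8}+Q^{2/3}\big).$$
\end{lem}

In both sums we split the argument $x$ of the Bessel function smoothly into ranges $x\asymp B$. By Weil's bound, the ranges $B<Q^{-A}$ contribute $O(1)$ for a suitable $A$, even when $k=2$. For a large constant $K_0$, put
\begin{equation}\label{def:JB}
\Xi=K_0(1+B),\qquad Y=\frac\Xi B,\qquad\mathcal J_B(x)=\frac{e^{-ix}}{Y\sqrt\Xi}\,V\Big(\frac xB\Big),
\end{equation}
where $V$ is a cutoff. Note that $(Y\sqrt\Xi)^{-1}\asymp\min(B,B^{-1/2})$. By the power series and the asymptotic expansion of $J_{k-1}$, each dyadic piece of $J_{k-1}$ is the real part of such a function $\mathcal J_B$. Kloosterman sums are real, so it suffices to bound the sums $\Sigma_\iota(B)$ in which $J_{k-1}$ is replaced by $\mathcal J_B$, for $Q^{-A}\le B\le Q^A$.

\section{Poincar\'e series on $SL_2$ and $SL_3$}\label{sec:poincare}

Let $d\in\{2,3\}$, let $G=SL_d(\R)$, and let $U$ be the group of upper unipotent matrices. A matrix of positive determinant is identified with its positive multiple in $G$. Put $g^*=J\,{}^tg^{-1}J^{-1}$, where $J$ is antidiagonal with alternating entries $\pm1$. This involution is trivial for $d=2$. For $d=3$ it preserves $U$ and interchanges $u_{12}$ and $u_{23}$. Given $Y\ge1$, put
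\begin{align*}
\psi_h(u)&=\e(hu_{12}),&\sa_y&=\diag(yY,1)&&(d=2),\\
\psi_h(u)&=\e(hu_{12}+u_{23}),&\sa_y&=\diag(yY,1,Y^{-1})&&(d=3).
\end{align*}

Let $\Gamma(\ell,D)$ be the group of $\gamma\in SL_d(\Z)$ that are diagonal modulo $D$ and have bottom row $\equiv(0,\dots,0,*)$ modulo $\ell$. The corresponding open compact subgroup $K\subset PGL_d(\widehat\Z)$ contains the diagonal torus. Hence $\Gamma(\ell,D)\backslash G=PGL_d(\mathbb Q)\backslash PGL_d(\mathbb A)/K$. For $(m,\ell D)=1$ we have the commuting normal Hecke operators
$$T_m\Theta(g)=m^{-(d-1)/2}\sum_{\alpha\in\Gamma(\ell,D)\backslash\mathcal M_m}\Theta(\alpha g),$$
where $\mathcal M_m$ is the set of integer matrices of determinant $m$ satisfying the same congruences.

For $0<\tau\le1$, let $\Omega_\tau$ be the set of $g\in G$ with entries $O(1)$ and with $g_{dj}=O(\tau)$ for $j<d$. Up to the implied constants, it is closed under products and inverses. Such archimedean analogues of $\Gamma_0(\ell)$ appear in the work of Jana and Nelson \cite{JN}.

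\subsection{A large sieve inequality}
Let $\Gamma=\Gamma(\ell,D)$ and $\Gamma_U=\Gamma\cap U$. Let $\phi$ be real, bounded and supported in $\Omega_\tau$. For $y>0$ and $0\neq h\in D^{-1}\Z$, define
$$\varphi_{y,h}(g)=y^{\frac{d-1}2}\int_U\psi_h(u)\phi(\sa_yu^{-1}g)\,du,\qquad P_{y,h}(g)=\sum_{\gamma\in\Gamma_U\backslash\Gamma}\varphi_{y,h}(\gamma g).$$
Then $P_{y,h}$ is bounded and compactly supported on $\Gamma\backslash G$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int_{\Gamma\backslash G}P_{y,h}\,\Theta=y^{\frac{d-1}2}\int_{\Gamma_U\backslash U}\int_G\psi_h(u)\phi(\omega)\Theta(u\sa_y^{-1}\omega)\,d\omega\,du.
\end{equation}
If $m$ is coprime to $\ell D$ and to $Dh$, then
\begin{equation}\label{eq:hecke}
T_mP_{y,h}=P_{my,mh}.
\end{equation}
This is the adjoint of the usual formula for the action of $T_m$ on Fourier coefficients (cf.\ \cite[Ch.~6]{Gold}). Indeed, write $\mathcal M_m=\bigsqcup\beta\Gamma$ with $\beta$ upper triangular, with diagonal $(m_1,\dots,m_d)$. Invariance under $\Gamma_U$ kills a term unless $m_{i+1}\mid m_i$ for all $i$. The sum over the entries $\beta_{i,i+1}$ then kills it unless $m_2=\dots=m_d=1$. What remains is the Poincar\'e series of $m^{-(d-1)/2}\varphi_{y,h}(\diag(m,1,\dots,1)\,\cdot)=\varphi_{my,mh}$.

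The next lemma should be compared with Blomer's large sieve \cite[Theorem 4]{Blomer}, which concerns sums of length $O(\ell)$.

\begin{lem}\label{lem:LS}
Let $\sH\subset D^{-1}\Z\setminus\{0\}$ be finite, and put $P=\sum_{h\in\sH}P_{y,h}$ and $\mathfrak n=\tau Y^{d-1}/\ell$. Then
$$\|P\|^2\ll D^3Y^{-1}|\sH|\,\|\phi\|_2^2\,(1+y\mathfrak n).$$
If $\alpha(p)$ is supported on primes $p\asymp X$ dividing neither $\ell D$ nor any $Dh$ with $h\in\sH$, then
$$\Big\|\sum_p\alpha(p)T_pP\Big\|^2\ll D^3Y^{-1}|\sH|\,\|\phi\|_2^2\,(1+Xy\mathfrak n)\sum_p|\alpha(p)|^2.$$
\end{lem}

\begin{proof}
We prove the second bound. The proof of the first is the same with $p=X=1$. By \eqref{eq:hecke}, we must bound the Poincar\'e series of $\varphi=\sum_{p,h}\alpha(p)\varphi_{py,ph}$. This function is supported in $U\sa^{-1}\Omega_\tau$, where $\sa=\sa_{Xy}$.

For fixed $g$, the set of $u$ with $\sa_yu^{-1}g\in\Omega_\tau$ has measure $O((yY)^{-1})$ if $d=2$, and $O((yY^2)^{-2})$ if $d=3$. By Cauchy's inequality, $\int_{U\backslash G}|\varphi_{y,h}|^2\ll Y^{1-d}\|\phi\|_2^2$ for every $y$. The frequencies $ph$ are distinct, so
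\begin{equation}\label{eq:seed}
\int_{\Gamma_U\backslash G}|\varphi|^2\ll D^3Y^{1-d}|\sH|\,\|\phi\|_2^2\sum_p|\alpha(p)|^2.
\end{equation}

Let $\Gamma_1\subset\Gamma$ be the subgroup with bottom row $(0,\dots,0,1)$, and put $\varphi_1(g)=\sum_{\Gamma_U\backslash\Gamma_1}\varphi(\gamma g)$. We claim that $\int_{\Gamma_1\backslash G}|\varphi_1|^2=\int_{\Gamma_U\backslash G}|\varphi|^2$. For $d=2$ we have $\Gamma_1=\Gamma_U$. For $d=3$ and $u\in U$ with $u_{12}=0$, we have
$$\varphi(\gamma ug)=\e(\gamma_{21}u_{13}+\gamma_{22}u_{23})\varphi(\gamma g)\qquad(\gamma\in\Gamma_1).$$
Distinct cosets in $\Gamma_U\backslash\Gamma_1$ give distinct characters, and the claim follows by orthogonality.

It remains to sum $\varphi_1(\gamma g)$ over $\Gamma_1\backslash\Gamma$, and we count the nonzero terms. The count is $\Gamma$-invariant, so we may take $g=u\sa^{-1}\omega$ with $\omega\in\Omega_\tau$. A coset is determined by its bottom row $\mathbf v\in\Z^d$, and $\ell\mid v_1$. If its term is nonzero, then $\sa_{dd}\mathbf vu\sa^{-1}$ is the bottom row of an element of $\Omega_\tau\Omega_\tau^{-1}$. Hence $v_1\ll\tau XyY^{d-1}$. Given $v_1$, there are $O(Y^{d-2})$ choices for the other coordinates. So there are $O(Y^{d-2}(1+Xy\mathfrak n))$ nonzero terms. Cauchy's inequality and \eqref{eq:seed} finish the proof.
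\end{proof}

\subsection{Test functions}
Let $\Xi\ge K_0$ and $T\ge1$. For $d=3$ we use the rescaled coordinates
\begin{equation}\label{eq:coords}
g_{12},\quad\Xi^{1/2}(g_{22}-g_{33}^{-1/2}),\quad\Xi g_{21};\qquad g_{13},\quad g_{23},\quad\log g_{33},\quad\Xi g_{32},\quad T\Xi g_{31}.
\end{equation}
For $d=2$ we use only the first three, with the conventions $g_{33}=1$ and $T=1$. Let $\mathfrak m(g)$ be the cofactor of $g_{11}$. Where the quantities \eqref{eq:coords} are bounded we have $\mathfrak m(g)\asymp1$, because $K_0$ is large. So they are indeed coordinates there.

A smooth function $F$ on $G$ has \emph{type} $(\Xi,T)$ if it is supported where these coordinates are $O(1)$, and its derivatives of each fixed order in these coordinates are $O(Q^\epsilon)$.

\begin{lem}\label{lem:factor}
Let $F$ have type $(\Xi,T)$, and put $\tau=(T\Xi)^{-1}$. Then $F(g)$ is a sum of $O(1)$ terms
$$\iint\phi(\omega)\phi'(\omega')F_1(\omega^{-1}g\omega'^*)\,d\omega\,d\omega'.$$
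Here $F_1$ has type $(\Xi,T)$, the functions $\phi,\phi'$ are real, bounded and supported in $\Omega_\tau$, and $\|\phi\|_2\|\phi'\|_2\vol(\supp F_1)\ll T$.
\end{lem}

\begin{proof}
Let $d=3$, and write $\se_{ij}$ for the matrix units. Let $\mathfrak X_1,\dots,\mathfrak X_8$ be
$$\tau\se_{31},\quad\tau\se_{32},\quad\Xi^{-1}\se_{21},\quad\Xi^{-1/2}\diag(1,-1,0),\quad\diag(1,1,-2),\quad\se_{12},\quad\se_{23},\quad\se_{13}.$$
Acting on the left, these are vector fields whose coefficients in the coordinates \eqref{eq:coords} are bounded, with bounded derivatives. This is seen by inspecting the row operations. In particular, the $\se_{ij}$ with $i<j$ fix $g_{31}$ and change the entries on or below the diagonal by $O(\Xi^{-1})$, while $\diag(1,1,-2)$ only rescales $g_{22}-g_{33}^{-1/2}$. Hence the $\mathfrak X_i$ preserve the type. The same holds on the right, once the factors in front of $\se_{32}$ and $\se_{21}$ are interchanged.

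Apply the identity $\mathfrak f(0)=\int_0^1\mathfrak f(t)\,dt-\int_0^1(1-t)\mathfrak f'(t)\,dt$ along each of the eight flows in turn, on each side. This gives the stated form, where $F_1$ is a derivative of $F$. The function $\phi$ is the density of the image of a measure with bounded density on $[0,1]^8$ under $(t_i)\mapsto\prod_i\exp(-t_i\mathfrak X_i)$. This map takes values in $\Omega_\tau$. It is injective with Jacobian $\asymp\Xi^{-7/2}T^{-2}$, because it is a rescaling of the lower--diagonal--upper decomposition. So $\|\phi\|_2^2\ll\Xi^{7/2}T^2$, and likewise for $\phi'$. Finally $\vol(\supp F_1)\ll\Xi^{-7/2}T^{-1}$.

For $d=2$, use $\Xi^{-1}\se_{21}$, $\Xi^{-1/2}\diag(1,-1)$ and $\se_{12}$, and replace $\Xi^{7/2}$ by $\Xi^{3/2}$.
\end{proof}

We will use the following function. Let $\beta$ be smooth and supported in $[-1,1]$, with $\beta(0)=\int\beta=1$. With $\Xi,Y,V$ as in \eqref{def:JB}, put
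\begin{equation}\label{def:F}
F(g)=\e\bigg(\frac{g_{11}+g_{22}-2g_{33}^{-1/2}}{Yg_{21}}\bigg)V\bigg(\frac{4\pi}{\Xi g_{21}g_{33}^{1/2}}\bigg)\beta\big(\Xi^{1/2}(g_{22}-g_{33}^{-1/2})\big)\beta(g_{12})\,\mathfrak m(g)F_0(g).
\end{equation}
Here $F_0=1$ if $d=2$. If $d=3$, then for a cutoff $\Psi_1$,
$$F_0(g)=\beta(g_{13})\beta(g_{23})\beta(\Xi g_{31})\beta(\Xi g_{32}-\Xi g_{21})\Psi_1(g_{33}).$$
The function $F$ has type $(\Xi,1)$. To check this for the exponential, note that $\Xi g_{21}\asymp1$ and $Y\ge1$, and write
$$g_{11}+g_{22}-2g_{33}^{-1/2}=\frac{(g_{22}-g_{33}^{-1/2})^2}{g_{22}}+\frac{g_{11}g_{22}g_{33}-1}{g_{22}g_{33}}.$$
Since $\det g=1$, the last numerator is a sum of monomials that each contain an entry below the diagonal.

\subsection{The spectral estimate}
Let $H>0$ and $\sa'=(\sa_H^*)^{-1}$. Let $\kappa$ be a real function on a discrete subset of $G$, invariant on each side under a lattice in $U$. Define
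\begin{equation}\label{def:Imh}
I(m,h)=\iint\sum_\gamma\kappa(\gamma)F(\sa_mu\gamma u'\sa')\,\overline{\psi_m(u)\psi_h(u'^*)}\,du\,du'.
\end{equation}
The integrals are mean values over the quotients of $U$ by lattices under which the integrand is invariant. They do not depend on the choice of these lattices.

\begin{prop}\label{prop:spectral}
Let $\Gamma=\Gamma(\ell D,1)$ and $\Gamma'=\Gamma(\ell,D)^*$. Suppose that $\kappa$ is left $\Gamma$-invariant, right $\Gamma'$-invariant, and supported on finitely many cosets. Suppose that
$$\cK:L^2(\Gamma'\backslash G)\to L^2(\Gamma\backslash G),\qquad\cK\Theta(g)=\sum_{\gamma\in G/\Gamma'}\kappa(\gamma)\Theta(\gamma^{-1}g),$$
commutes with $T_p$ for $p\nmid\ell D$. Let $a$ be admissible, let $F$ have type $(\Xi,T)$, and let $\sH\subset D^{-1}\Z\setminus\{0\}$. Assume that $\ell,D,\Xi,T,Y,H^{\pm1}$ and the elements of $\sH$ are $O(Q^A)$. Then
$$\sum_ma(m)m^{\frac{d-1}2}\sum_{h\in\sH}I(m,h)\ll Q^\epsilon\,\frac{D^2T\|\cK\|\,|\sH|^{1/2}}{YH^{(d-1)/2}}\bigg(1+\big(1+H+E_d\sqrt H\big)\frac{Y^{d-1}}{T\Xi\ell}\bigg).$$
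\end{prop}

\begin{proof}
Replace $F$ by one of the terms in Lemma \ref{lem:factor}. Let $\mathsf R(F_1)\Theta(g)=\int_GF_1(x)\Theta(gx)\,dx$. The integral kernel of $\mathsf R(F_1)\cK$ is $\sum_\gamma\kappa(\gamma)F_1(x^{-1}\gamma x')$. Let $P_m=P_{m,m}$, formed with $\Gamma$ and $\phi$. Let $P'(g)=\sum_{h\in\sH}P_{H,h}(g^*)$, formed with $\Gamma(\ell,D)$ and $\phi'$. Replace $u$ by $u^{-1}$ in \eqref{def:Imh} and use \eqref{eq:unfold} twice. The sum to be bounded becomes
\begin{equation}\label{eq:inner}
\frac{H^{-(d-1)/2}}{\vol((\Gamma'\cap U)\backslash U)}\Big\langle\sum_ma(m)P_m,\ \mathsf R(\overline{F_1})\cK P'\Big\rangle .
\end{equation}
The volume is at least $1$. Put $M=\ell Dq_0$. By \eqref{eq:hecke},
$$\sum_ma(m)P_m=\sum_{m_0\mid M^\infty}\Big(\sum_{(m,M)=1}a(m_0m)T_m\Big)P_{m_0}.$$

We use the spectral decomposition of $L^2(\Gamma\backslash G)$ (see \cite{MW}). Its constituents are induced from the discrete spectra of Levi subgroups, and the discrete spectra of $GL(2)$ and $GL(3)$ consist of cusp forms and characters. A constituent that involves a character of $GL(2)$ or $GL(3)$ has no generic Fourier coefficients. By \eqref{eq:unfold}, it is orthogonal to $P_{m_0}$. The other constituents are indexed by $\pi\in\mathfrak A_d$ of conductor dividing $\ell D$ \cite{JPSS}, and $T_m$ acts on them by $\lambda_\pi(m)$.

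On such a constituent,
\begin{equation}\label{eq:arch}
\mathfrak c(\pi)^\epsilon\,\|\mathsf R(\overline{F_1})\|\ll Q^\epsilon\vol(\supp F_1).
\end{equation}
Indeed, the archimedean conductor is bounded by a polynomial in the eigenvalues of the Casimir operators. Applying one of these operators to $F_1$ costs a factor $O(Q^A)$. Interpolating with the bound $\|\mathsf R(\overline{F_1})\|\le\|F_1\|_1$ gives \eqref{eq:arch}.

Apply Lemmas \ref{lem:key} and \ref{lem:amp} to each $\pi$, with $X$ a sufficiently large power of $Q$. Put $\mathcal P_\nu=\sum_p\alpha_\nu(p)T_p$. By \eqref{eq:arch} and Cauchy's inequality over the spectrum, the inner product in \eqref{eq:inner} is
$$\ll Q^\epsilon\vol(\supp F_1)\|\cK\|\sum_{\substack{m_0\mid M^\infty\\ m_0\le Q^A}}m_0^{-1/2}\Big(\|P_{m_0}\|\,\|P'\|+E_d\sum_{\nu=1}^3\|\mathcal P_\nu P_{m_0}\|\,\|\mathcal P_\nu P'\|\Big).$$
Here we used that $\cK$ commutes with $\mathcal P_\nu$. The involution $*$ carries $\mathcal P_\nu$ to its adjoint, and $\mathcal P_\nu$ is normal. So Lemma \ref{lem:LS} applies to $P'$ as well as to $P_{m_0}$. With $\mathfrak n=Y^{d-1}/(T\Xi\ell)$, it bounds each summand by
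$$Q^\epsilon D^{3/2}Y^{-1}|\sH|^{1/2}\|\phi\|_2\|\phi'\|_2\Big((1+\mathfrak n)^{1/2}(1+H\mathfrak n)^{1/2}+E_d\sqrt H\,\mathfrak n\Big).$$
There are $O(Q^\epsilon)$ values of $m_0$, and Lemma \ref{lem:factor} completes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:Sigma0} -- sums of Kloosterman sums}\label{sec:GL2}

\begin{lem}\label{lem:GL2}
Let $a$ be admissible, let $r,s\le Q^A$ be any coprime integers, and let $Q^{-A}\le B\le Q^A$. Then
$$\sum_ma(m)\sum_{\substack{c\equiv0\ (s)\\ (c,r)=1}}\frac{S(m\bar r,1;c)}{c\sqrt r}\mathcal J_B\Big(\frac{4\pi\sqrt m}{c\sqrt r}\Big)\ll Q^\epsilon\Big(\min(1,B)+\frac{E_2}{rs}\Big).$$
\end{lem}

\begin{proof}
Take $d=2$, $\ell=rs$, $D=H=1$ and $\sH=\{1\}$, and let $F$ be as in \eqref{def:F}. Let $\kappa$ be the indicator function of
$$W_r\Gamma_0(rs)=\bigg\{\begin{pmatrix}x\sqrt r&b/\sqrt r\\ c\sqrt r&y\sqrt r\end{pmatrix}:\ x,y,b,c\in\Z,\ \ s\mid c,\ \ rxy-bc=1\bigg\}.$$
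Then $\cK$ is the Atkin--Lehner involution, so $\|\cK\|=1$. Only $c>0$ meets the support of $F$. Unfolding \eqref{def:Imh} gives
$$I(m,1)=\sum_c\frac{S(m\bar r,1;c)}{c^2r}\iint F(\sa_m\gamma\sa')\,\e\Big(-\frac{m\gamma_{11}+\gamma_{22}}{c\sqrt r}\Big)d\gamma_{11}\,d\gamma_{22},$$
where $\gamma$ runs over the elements of $G$ with $\gamma_{21}=c\sqrt r$.

The matrix $g=\sa_m\gamma\sa'$ has $g_{11}=\sqrt m\,\gamma_{11}$, $g_{22}=\gamma_{22}/\sqrt m$ and $g_{21}=c\sqrt r/(Y\sqrt m)$. So the exponential is $\e(-(g_{11}+g_{22})/Yg_{21})$, and the measure is $g_{21}\mathfrak m(g)^{-1}dg_{12}\,dg_{22}$. By \eqref{def:F}, the double integral equals $\frac{c\sqrt r}{\sqrt m}\mathcal J_B\big(\frac{4\pi\sqrt m}{c\sqrt r}\big)$. Thus the sum in the lemma is $\sum_ma(m)\sqrt m\,I(m,1)$. By Proposition \ref{prop:spectral}, this is $\ll Q^\epsilon(Y^{-1}+E_2/rs)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Sigma0}]
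In $\Sigma_0(B)$, write $c=qc_1$ and fix $c_1$, which is coprime to $r$. Then $c$ runs over the multiples of $sc_1$ that are coprime to $r$. Let $x$ be the argument of $\mathcal J_B$. The factor $\Psi(c/c_1Q')$ vanishes unless $B\asymp\sqrt N/(c_1Q'\sqrt r)$, and then it acts as a cutoff in $(m/N,x/B)$. After separating variables, Lemma \ref{lem:GL2} gives
$$\Sigma_0(B)\ll Q^\epsilon\sum_{c_1\le Q^A}\Big(\frac{\sqrt N}{c_1Q'}+\frac{E_2}{c_1}\Big)\ll Z^A\Big(\frac{\sqrt N}Q+E_2\Big).$$
This proves the lemma, and with it Proposition \ref{prop:unsigned}.
\end{proof}

\section{Proof of Lemma \ref{lem:Sigma1} -- sums of hyper-Kloosterman sums}\label{sec:GL3}

We write $x\preccurlyeq y$ for $x\ll Z^Ay$. By hypothesis, $E_d\le Q^{d/6}$. If $B\le Z^{-2}$, we apply Lemma \ref{lem:GL2} for each $q$ and obtain $\Sigma_1(B)\ll Q^{1+\epsilon}Z^{-2}+Q^{1/3+\epsilon}$. From now on let $B>Z^{-2}$, so that $Y\preccurlyeq1$. Put
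$$C=(N/Q')^{1/2},\qquad H=C/Q',\qquad D=rs.$$
The moduli in $\Sigma_1(B)$ satisfy $c\asymp C/B$, so we may assume that $B\ll C$.

\subsection{Poisson summation in the level}
Poisson summation in $q$ modulo $rc$ gives $\Sigma_1(B)=\sum_ma(m)\sum_{h\in r^{-1}\Z}\mathcal S(m,h)$, where
\begin{align*}
\mathcal S(m,h)&=\sum_{c\equiv0\ (s)}\frac{K(m,h;c)}{rc^2}\int_0^\infty\frac{\Psi(q/Q')}{\sqrt q}\,\mathcal J_B\Big(\frac{4\pi\sqrt m}{c\sqrt q}\Big)\e\Big(-\frac{hq}c\Big)dq,\\
K(m,h;c)&=\sum_{\substack{x,y\bmod c,\ \ z\bmod rc\\ r\mid z,\ \ xyz\equiv1\ (c)}}\e\Big(\frac{mx+y+hz}c\Big).
\end{align*}

For $h=0$ we have $K(m,0;c)=\delta_{(c,r)=1}\,\mu(c)\mathfrak r_c(m)$. The integral is negligible unless $B\le Q^\epsilon$, and then it acts as $\sqrt{Q'}$ times a cutoff in $m/N$. Write $m=m_0m'$ with $m_0\mid(cq_0)^\infty$ and $(m',cq_0)=1$. Then $\mathfrak r_c(m)=\mathfrak r_c(m_0)\ll\sqrt{cm_0}$. Lemma \ref{lem:key} for the trivial character gives
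\begin{equation}\label{eq:hzero}
\sum_ma(m)\mathcal S(m,0)\ll Q^{1/2+\epsilon}E_1\sum_cc^{-3/2}\ll Q^{2/3+\epsilon}.
\end{equation}

By integration by parts, the nonzero frequencies outside
$$\sH=\{h\in r^{-1}\Z:0<|h|\le ZYH\}$$
are negligible. We have $|\sH|\preccurlyeq H$. If $\sH$ is empty, the lemma is proved. This always happens in the application to Theorem \ref{thm:power} with $\iota=0$, where $\cN\ll Q^{3-\delta_0/2}$ and $\eta$ is small. Otherwise $1\preccurlyeq H\preccurlyeq Q^{1/2}$, and hence
\begin{equation}\label{eq:polarsize}
1+H+E_3\sqrt H\preccurlyeq\sqrt{QH}\preccurlyeq\sqrt C.
\end{equation}

\subsection{Passing to $SL_3(\Z)$}
Take $d=3$, and put $\rho=(mH)^{1/3}=C(m/N)^{1/3}$. Let $F$ be as in \eqref{def:F}, with $\Psi_1(x)=\Psi(\rho x/C)(\rho x/C)^{-1/2}$. Let $\kappa_0$ be the indicator function of the set of $\gamma\in SL_3(\Z)$ with $rs\mid\gamma_{31}$, $s\mid\gamma_{32}$ and $r\mid\gamma_{33}$.

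\begin{lem}\label{lem:cell}
Define $I(m,h)$ by \eqref{def:Imh} with $\kappa(\gamma)=\delta_{\gamma_{31}=0}\,\kappa_0(\gamma)$. Then
$$\mathcal S(m,h)=\frac{Y^3m\rho}{\sqrt{Q'}}\,I(m,h).$$
\end{lem}

\begin{proof}
For $g=\sa_m\gamma\sa'$ we have
\begin{equation}\label{eq:entries}
\rho g=\begin{pmatrix}m\gamma_{11}&mY\gamma_{12}&mHY^2\gamma_{13}\\ Y^{-1}\gamma_{21}&\gamma_{22}&HY\gamma_{23}\\ Y^{-2}\gamma_{31}&Y^{-1}\gamma_{32}&H\gamma_{33}\end{pmatrix}.
\end{equation}
We use the lattice $U(\Z)$ on the left. On the right we use its subgroup defined by $r\mid u'_{23}$, which has covolume $r$.

Let $\gamma_{31}=0$. The entries $c_1=\gamma_{21}$ and $c_2=\gamma_{32}$ are unchanged by $\gamma\mapsto u\gamma u'$, and they are positive on the support of $F$. The diagonal entries of $u\gamma u'$ are
$$\gamma_{11}+c_1u_{12},\qquad\gamma_{22}+c_2u_{23}+c_1u'_{12},\qquad\gamma_{33}+c_2u'_{23}.$$
The variables $u_{13}$ and $u'_{13}$ translate $\gamma_{12}$ and $\gamma_{23}$ by $c_2u_{13}$ and $c_1u'_{13}$. These five entries are coordinates on the set $\mathcal X$ of elements of $G$ with $\gamma_{31}=0$ and the given $c_1,c_2$. Hence the subgroup $u_{23}=0$ of $U\times U$ acts simply transitively on $\mathcal X$.

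The stabilizer of an integral $\gamma$ in $U\times U$ is therefore a rational one-parameter group. On it we have $u_{12}=u'_{23}=0$ and $c_2u_{23}+c_1u'_{12}=0$. The character in \eqref{def:Imh} is nontrivial on this group unless $c_1=c_2$. So only the terms with $c_1=c_2=c$ contribute.

For these terms put $\chi(\gamma)=\e((m\gamma_{11}+\gamma_{22}+h\gamma_{33})/c)$. Then $\chi(u\gamma u')=\psi_m(u)\chi(\gamma)\psi_h(u'^*)$. Unfolding along the subgroup $u_{23}=0$ gives
$$I(m,h)=\sum_{c\equiv0\ (s)}\frac1{rc^5}\Big(\sum_\gamma\chi(\gamma)\Big)\int_{\mathcal X}F(\sa_m\gamma\sa')\overline{\chi(\gamma)}\,d\gamma_{11}\,d\gamma_{22}\,d\gamma_{33}\,d\gamma_{12}\,d\gamma_{23}.$$
In the inner sum, $\gamma_{11},\gamma_{22},\gamma_{12},\gamma_{23}$ run modulo $c$, and $\gamma_{33}$ runs over the multiples of $r$ modulo $rc$. They are subject to the solubility in $\gamma_{13}\in\Z$ of
$$\gamma_{11}\gamma_{22}\gamma_{33}-c(\gamma_{11}\gamma_{23}+\gamma_{33}\gamma_{12})+c^2\gamma_{13}=1.$$
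This requires $\gamma_{11}\gamma_{22}\gamma_{33}\equiv1\pmod c$, and it then holds for exactly $c$ pairs $(\gamma_{12},\gamma_{23})$. So the inner sum is $cK(m,h;c)$.

In the integral, write $\gamma_{33}=q$. By \eqref{eq:entries},
$$\frac{m\gamma_{11}+\gamma_{22}}c=\frac{g_{11}+g_{22}}{Yg_{21}},\qquad\frac1{Yg_{21}g_{33}^{1/2}}=\frac{\sqrt m}{c\sqrt q},\qquad\frac{\rho g_{33}}C=\frac q{Q'}.$$
We replace the coordinate $g_{11}$ by $g_{13}$, using $\mathfrak m(g)\,|dg_{11}|=g_{21}g_{32}\,|dg_{13}|$. Then
$$d\gamma_{11}\,d\gamma_{22}\,d\gamma_{12}\,d\gamma_{23}=\frac{c^2}{m\rho Y^4\,\mathfrak m(g)}\,dg_{13}\,dg_{22}\,dg_{12}\,dg_{23}.$$
By \eqref{def:F} and \eqref{def:JB}, the integral over these four variables equals
$$\frac{c^2\sqrt{Q'}}{m\rho Y^3}\cdot\frac{\Psi(q/Q')}{\sqrt q}\,\mathcal J_B\Big(\frac{4\pi\sqrt m}{c\sqrt q}\Big)\e\Big(-\frac{hq}c\Big).$$
The lemma follows.
\end{proof}

\subsection{The delta method}
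By \eqref{eq:entries}, every matrix that meets the support of $F$ has $|\gamma_{31}|\le\rho Y^2/\Xi$. Since $CY^2/\Xi=CY/B\gg1$, we may choose $L\ge1$ with
$$L\asymp Y(C/\Xi)^{1/2},\qquad\rho Y^2/\Xi\le L^2.$$
Let $\mathsf w$ be smooth and supported in $[L,3L]$, with $\sum_b\mathsf w(b)=1$ and $\mathsf w^{(j)}\ll_jL^{-1-j}$. For an integer $x$ with $|x|\le L^2$, the identity of \cite{DFI} reads
$$\delta_{x=0}=\sum_{b\mid x}\Big(\mathsf w(b)-\mathsf w\Big(\frac{|x|}b\Big)\Big)=\sum_{b\le3L}\frac1b\sum_{\ell\mid b}\mathfrak r_\ell(x)\Big(\mathsf w(b)-\mathsf w\Big(\frac{|x|}b\Big)\Big).$$
The entry $\gamma_{31}$ is invariant under $U\times U$. Hence
\begin{equation}\label{eq:delta}
I(m,h)=\sum_{b\le3L}\frac1{bL}\sum_{\ell\mid b}I_{b,\ell}(m,h),
\end{equation}
where $I_{b,\ell}$ is defined by \eqref{def:Imh} with
$$\kappa_\ell(\gamma)=\mathfrak r_\ell(\gamma_{31})\kappa_0(\gamma),\qquad F_b(g)=L\Big(\mathsf w(b)-\mathsf w\Big(\frac{\rho Y^2|g_{31}|}b\Big)\Big)F(g).$$
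The function $F_b$ has type $(\Xi,T)$ with $T=3L/b$.

\begin{lem}\label{lem:incidence}
The function $\kappa_\ell$ satisfies the hypotheses of Proposition \ref{prop:spectral}, and its operator has norm $\|\cK_\ell\|\ll D^A\ell^{3/2}$.
\end{lem}

\begin{proof}
The group $\Gamma'$ consists of the matrices that are diagonal modulo $D$ and have first column $\equiv{}^t(*,0,0)$ modulo $\ell$. The formula for $\kappa_\ell$ defines a function on $PGL_3(\Z/\ell D\Z)$. It is invariant on the left and on the right under the open compact subgroups attached to $\Gamma$ and $\Gamma'$. So $\cK_\ell$ is a convolution at the primes dividing $\ell D$, and it commutes with the other Hecke operators.

For $\alpha\in SL_3(\Z)$ we have $\cK_\ell\Theta(\alpha g)=\sum_\gamma\kappa_\ell(\alpha\gamma)\Theta(\gamma^{-1}g)$. Hence $\|\cK_\ell\|$ is at most the norm of the finite matrix $(\kappa_\ell(\alpha\gamma))$, where $\alpha\in\Gamma\backslash SL_3(\Z)$ and $\gamma\in SL_3(\Z)/\Gamma'$. Split this matrix into $O(D^A)$ blocks according to the classes of $\alpha$ and $\gamma$ modulo $D$. Then $\kappa_0$ is constant on each block.

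Let $\mathbf v$ be the bottom row of $\alpha$ and $\mathbf v'$ the first column of $\gamma$, viewed in $\mathbb P^2(\Z/\ell\Z)$. Each point arises from $O(D^A)$ cosets. So it suffices to show that the matrix $(\mathfrak r_\ell(\mathbf v\cdot\mathbf v'))$ has norm at most $\ell^{3/2}$. This matrix is the compression of the Fourier matrix $(\e(\mathbf v\cdot\mathbf v'/\ell))$ on $(\Z/\ell\Z)^3$ to the functions that are supported on primitive vectors and invariant under units. The Fourier matrix has norm $\ell^{3/2}$.
\end{proof}

\subsection{Conclusion of the proof}
The factor $\rho/C$ and the function $F_b$ depend smoothly on $m/N$. We separate this variable by Mellin inversion, which preserves the type of $F_b$. Now combine Lemma \ref{lem:cell}, \eqref{eq:delta}, Proposition \ref{prop:spectral}, Lemma \ref{lem:incidence} and \eqref{eq:polarsize}. Since $Q'H=C$ and $T=3L/b$, we obtain
\begin{align*}
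\sum_ma(m)\sum_{h\in\sH}\mathcal S(m,h)&\preccurlyeq\frac C{\sqrt{Q'}}\sum_{b\le3L}\frac1{bL}\sum_{\ell\mid b}\frac{T\ell^{3/2}}{\sqrt H}\Big(1+\frac{\sqrt C}{T\Xi\ell}\Big)\\
&\preccurlyeq\sqrt C\sum_{b\le3L}\frac1{\sqrt b}\Big(1+\frac{\sqrt C}{\Xi L}\Big)\preccurlyeq\sqrt{CL}\preccurlyeq C^{3/4}.
\end{align*}
In the last line we used $\sqrt C\ll\Xi L$ and $L\preccurlyeq\sqrt C$. Since $C^{3/4}\preccurlyeq(N/Q)^{3/8}$, this and \eqref{eq:hzero} prove Lemma \ref{lem:Sigma1}. Proposition \ref{prop:signed} and Theorem \ref{thm:power} follow.

\section{Proof of Theorem \ref{thm:main} -- comparison with $O(N)$}\label{sec:rmt}

Put
$$\mathcal Y(z,w)=\frac{\prod_{i,j}(z_i+w_j)}{\prod_{i<j}(z_i+z_j)\prod_{i\le j}(w_i+w_j)}.$$
Recall that $z_S=\sum_{j\in S}z_j$, and define
$$\mathscr I_S(\Phi)=\frac1{(\pi i)^n}\int_{\tRe w_j=4j}\Phi\Big(\frac w{2\pi i}\Big)\prod_j\Big(\partial_{z_j}+\frac12\Big)\Big(e^{-z_S}\mathcal Y(z^S,w)\Big)\Big|_{z=w}dw.$$

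\begin{lem}\label{lem:NTlimit}
For $q\asymp Q$ we have $\mathcal I_q[\fD_q^S]=\mathcal A_q(0,0)\mathscr I_S(\Phi)+O(\mathcal A_q^*/\log Q)$.
\end{lem}

\begin{proof}
In \eqref{def:Iq}, take $\tRe w_j=4j/\log Q$ and rescale $z$ and $w$ by $\log Q$. Compute the derivatives by Cauchy's formula on the circles $|z_j-w_j|=1$. On these circles, all the factors in the denominator of $\mathcal Y(z^S,w)$ have modulus at least $2$. In \eqref{def:Dq} the numerator and the denominator each contain $n^2$ zeta factors. By \eqref{eq:Aq},
$$\fD_q^S\Big(\frac z{\log Q},\frac w{\log Q}\Big)=\mathcal A_q(0,0)e^{-z_S}\mathcal Y(z^S,w)+O\Big(\frac{\mathcal A_q^*(1+|w|)^A}{\log Q}\Big).$$
For $|w|\le\sqrt{\log Q}$ this follows from Taylor expansion. For larger $|w|$ it follows from trivial bounds. Also $\mathfrak g_q(w_j/\log Q)=\frac12\log Q+O(1+|w_j|)$. The lemma follows from the rapid decay of $\Phi(w/2\pi i)$.
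\end{proof}

\begin{lem}\label{lem:RMTlimit}
As $N\to\infty$, the average of $\sum_{j_1,\dots,j_n}\Phi(N\theta_{j_1}/\pi,\dots,N\theta_{j_n}/\pi)$ tends to $\sum_S(\pm1)^{|S|}\mathscr I_S(\Phi)$. The sign is $+$ for $SO(2N)$ and $-$ for $O^-(2N+2)$.
\end{lem}

\begin{proof}
Let $X$ be the random matrix and $2N'$ its size. We may extend the sum to all translates $\theta_j+2\pi\Z$, with an error $o(1)$. The points $i\theta_j+2\pi i\Z$ are the zeros of $e^{N'z}\det(1-e^{-z}X)$, and this function is even or odd. So the extended sum is given by \eqref{def:Iq}, with $\mathcal U=N/\pi$, with $N'$ in place of $\mathfrak g_q$, and with
$$R(z,w)=\prod_j\frac{\det(1-e^{-z_j}X)}{\det(1-e^{-w_j}X)}.$$
Put $\mathfrak z(x)=(1-e^{-x})^{-1}$. For $\tRe w_j>0$, the average of $R$ is
$$\sum_S(\pm1)^{|S|}e^{-2N'z_S}\frac{\prod_{i<j}\mathfrak z(z_i^S+z_j^S)\prod_{i\le j}\mathfrak z(w_i+w_j)}{\prod_{i,j}\mathfrak z(z_i^S+w_j)}.$$
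For $SO(2N)$ this is \cite[Theorem 4.3]{CFZ}. For $O^-(2N+2)$, the eigenvalues other than $\pm1$ are distributed as in $USp(2N)$, by Weyl's integration formula. The eigenvalues $\pm1$ contribute the factor $\prod_j\mathfrak z(2w_j)/\mathfrak z(2z_j)$. The formula then follows from \cite[Theorem 4.2]{CFZ} and the identity $\mathfrak z(-2z)=-e^{-2z}\mathfrak z(2z)$. Finally we rescale $z$ and $w$ by $2N$ and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $q\mapsto\mathcal A_q(0,0)$ is multiplicative, takes values in $[0,1]$, and equals $1-1/p$ at a prime $p$. Hence
$$N_0(Q):=\sum_q\Psi\Big(\frac qQ\Big)\mathcal A_q(0,0)\sim c_0\,Q\int\Psi$$
for some $c_0>0$. Also $\sum_{q\ll Q}\mathcal A_q^*\ll Q$. By Theorem \ref{thm:power} and Lemma \ref{lem:NTlimit},
$$\sum_q\Psi\Big(\frac qQ\Big)\sum_{f\in\mathcal H_k(q)}\varpi_f\epsilon_f^{\,\iota}D_f(\Phi)=N_0(Q)\sum_{|S|\equiv\iota\ (2)}\mathscr I_S(\Phi)+O\Big(\frac Q{\log Q}\Big)$$
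in the ranges of that theorem. The case $n=0$ gives $N^\pm(Q)=\frac12N_0(Q)+O(Q^{1-\delta})$.

We detect the sign by $\frac12(1\pm\epsilon_f)$. For $\sigma<11/3$, the average of $D_f(\Phi)$ over the forms with $\epsilon_f=\pm1$ is therefore $\sum_S(\pm1)^{|S|}\mathscr I_S(\Phi)+O(1/\log Q)$. This matches Lemma \ref{lem:RMTlimit}. For $\sigma<4$, the average over all forms is the mean of the two limits in that lemma, with the same error.

Each centered moment is a linear combination of such averages, taken with $\Phi=\bigotimes_{i\in I}\Phi_i$ for $I\subset[n]$. The coefficients are the same for $L$-functions and for matrices. This proves (i) and (ii).
\end{proof}

\begin{rem}\label{rem:three}
Moving all the contours to the right by the same amount shows that $\mathscr I_S(\Phi)=0$ when $\sigma\le|S|$. On the other hand, for $n=3$,
$$\mathscr I_{[3]}(\Phi)=-\frac1{(2\pi i)^3}\int\Phi\Big(\frac w{2\pi i}\Big)e^{-w_1-w_2-w_3}\prod_{i<j}\Big(\frac{w_i-w_j}{w_i+w_j}\Big)^2\frac{dw}{w_1w_2w_3}.$$
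This pairs $\widehat\Phi$ with the translate by $(1,1,1)$ of a nonzero homogeneous distribution supported in $[0,\infty)^3$. So for every $\sigma>3$ there are test functions for which it is nonzero.
\end{rem}

\end{document}
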